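\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fz}{\mathfrak z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}

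\begin{document}

\title[Varieties of Lie algebras of associative type]
{On the finite basis property for varieties\\ of Lie algebras of associative type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in characteristic $0$ a variety of Lie algebras is finitely based whenever its cocharacter lies in a hook. The same proof gives a finite basis for the graded identities of every finite dimensional Lie superalgebra and for the identities of its Grassmann envelope.
\end{abstract}

\maketitle

Throughout, $K$ is a field of characteristic $0$. Lie products are written by juxtaposition, and enveloping algebras act on the right. For a variety $\mathfrak V$ of Lie algebras, $P_m(\mathfrak V)$ is the multilinear component of degree $m$ of its free algebra, a module over the symmetric group $\mathfrak S_m$. The variety is of \emph{associative type} if there are $p,q$ such that the partitions $\lambda$ occurring in all $P_m(\mathfrak V)$ lie in the hook $\lambda_{p+1}\leq q$, see \cite{M} and \cite[Chapter 12]{GZ}. Every proper variety of associative algebras has the analogous property \cite{AR}, and A.\,R. Kemer \cite{Ke} proved that all these varieties are finitely based.

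For Lie algebras the Specht problem has a negative answer in positive characteristic \cite{VL,D1} and is open in characteristic $0$, see \cite[Problem 8.9]{D2}. A.\,N. Krasilnikov \cite{Kr} obtained a positive answer for algebras with nilpotent commutator ideal. The closest result to ours is due to A.\,V. Iltyakov \cite{I}, who treated finite dimensional Lie algebras and, more generally, finitely generated ones whose adjoint associative algebra is PI. All these algebras generate varieties of associative type. We solve the problem for the whole class.

\begin{theorem}\label{main}
Every variety of Lie algebras of associative type over a field of characteristic $0$ has a finite basis of its identities.
\end{theorem}

The proof takes eight steps. The trace operators in Step 2 are those of Razmyslov \cite{R} and Zubrilin \cite{Z}. The finiteness over symmetric polynomials used in Steps 3 and 4 is in the spirit of \cite{Kr} and \cite{St}, and the passage to finitely generated superalgebras with Capelli identities in Step 8 follows \cite{Ke}. Steps 5--7 deal with nonabelian chief factors on which the algebra may act by outer derivations. Extending scalars, we assume that $K$ is algebraically closed and uncountable.

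\medskip

1. Let $F$ be the free Lie superalgebra on a finite dimensional superspace $V$. We denote by $F^c$ the terms of its lower central series and by $U=K\oplus U_+$ its enveloping algebra. Derivations and endomorphisms of $F$, and maps in $\Hom(V,-)$, are always even. A \emph{T-ideal} is an ideal stable under all derivations. It is graded by degree and parity and is stable under endomorphisms. A superalgebra \emph{satisfies Capelli identities} if, for some $r$, it satisfies all multilinear polynomials which are alternating, in the ordinary sense, in $r$ variables of the same parity.

Let $D_+$ be the Lie algebra of derivations sending $V$ to $F^2$, and let $D$ be spanned by $D_+$ and the Euler derivation. A \emph{module} is a $D$-module, and \emph{noetherian} refers to $D$-submodules. Apart from spaces built from local sections in Steps 5--7, all modules are graded by the eigenvalues of the Euler derivation, are bounded below and have finite dimensional components. We call a T-ideal $R$ \emph{good} if all tensor powers of $F/R$ are noetherian. In Steps 1--7 we prove that
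\begin{equation}\label{goal}
\text{\emph{if $F/R$ satisfies Capelli identities, then $R$ is good.}}
\end{equation}

Let $B=K\oplus B_+$ be a finitely generated commutative graded algebra on which $D$ acts by derivations. A $(B,D)$-module is a module with an action of $B$ obeying the Leibniz rule. It is \emph{$\fb$-torsion} if each of its elements is killed by a power of the ideal $\fb$.

\begin{claim}\label{hilbert}
Let $N$ be a $(B,D)$-module which is finite over $B$, let $M$ be noetherian, and let $Y$ be a $(B,D)$-subquotient of $N\otimes M$. Then the $(B,D)$-submodules of $Y$ satisfy the ascending chain condition and the Artin--Rees lemma for every $D$-stable ideal $\fb$ of $B$. In particular, every $\fb$-torsion $(B,D)$-subquotient of $Y$ is a subquotient of some $Y/\fb^qY$.
\end{claim}

\begin{proof}
To a submodule of $N\otimes M$ assign the span of the components of lowest $N$-degree of its homogeneous elements. This preserves Hilbert series. The resulting space is stable under $B$ and under $D_+$ acting on $M$ alone. These two actions commute, so the usual proof of Hilbert's basis theorem gives the chain condition. Applying it to $\bigoplus\fb^q$ and $\bigoplus\fb^qN$ we obtain the Artin--Rees lemma, and the last statement follows.
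\end{proof}

By Hopf's formula, $(R\cap F^2)/RF=H_2(F/R)$ is a subquotient of $(F/R)^{\otimes2}$. Hence a good $R$ is finitely generated as a T-ideal. So the union of a chain of T-ideals which are not good is not good. Suppose that (\ref{goal}) fails. By Zorn's lemma we may assume that $L=F/R$ satisfies Capelli identities, that $R$ is not good, and that every larger T-ideal is good.

For a nonzero T-ideal $C$ of $L$, call a module \emph{$C$-small} if it has a finite filtration whose factors are, up to a shift of degree, subquotients of tensor powers of $L/C$. Such modules are noetherian and are closed under tensor products. If $C$ were central, Hopf's formula would show that $C$, and hence $L$, is $C$-small. Thus $L$ has no nonzero central T-ideals.

\medskip

2. We first record a fact about traces.

\begin{claim}\label{traces}
Let $t$ be a graded linear map from $U$ to a commutative algebra, satisfying the pure trace identities of $n\times n$ matrices. Then the algebra $T$ generated by its values is finitely generated. It is finite over the subalgebra $T_0$ generated by the $t(w^j)$ with $w\in F$ even and $j\leq n$, and $T_0$ is finitely generated.
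\end{claim}

\begin{proof}
The algebra $T$ is a quotient of an algebra of matrix invariants \cite{P}. So it is finitely generated and its $K$-points come from representations of $U$. If all $t(w^j)$ vanish at a point, then the even elements of $F$, and hence the odd ones, act nilpotently. By Jacobson's theorem on weakly closed sets, $U_+$ acts nilpotently and the point is the origin. The graded Nakayama lemma and the Artin--Tate lemma finish the proof.
\end{proof}

Let $\widehat U$ be generated by $U$ and the parity automorphism of $F$. It acts on $F$. A \emph{form of degree $n$} is an alternating multilinear map from $F$ to $U$ which is a linear combination of maps
\[
a_0\,(x_{\sigma(1)}b_1)\,a_1\cdots(x_{\sigma(n)}b_n)\,a_n,\qquad a_i\in U,\quad b_i\in\widehat U,\quad\sigma\in\mathfrak S_n,
\]
where $x_{\sigma(i)}b_i\in F\subset U$. The values of the forms span an ideal $\mathfrak K_n$ of $U$, stable under derivations, and $L\mathfrak K_n=0$ for large $n$. Choose a nonzero T-ideal $C_1$ with $C_1\mathfrak K_{n+1}=0$ and $n$ minimal. If $L$ has nonzero abelian T-ideals, make the choice among those only. By minimality,
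\begin{equation}\label{faithful}
z\in C_1,\quad z\mathfrak K_n=0\quad\Longrightarrow\quad z=0.
\end{equation}
Put $C=C_1\mathfrak K_n$. For a form $f$ of degree $n$ and $b\in\widehat U$ set
\[
f^b(x)=\sum_if(x_1,\ldots,x_ib,\ldots,x_n),\qquad t_b(cf(x))=cf^b(x),\quad c\in C_1.
\]
If $g$ is another such form, alternation in $n+1$ arguments gives, modulo $\mathfrak K_{n+1}$,
\[
f^b(x)g(y)\equiv\sum_{i,j}f(\ldots,y_j,\ldots)\,g(\ldots,x_ib,\ldots)\equiv f(x)g^b(y),
\]
where $y_j$ replaces $x_i$ and $x_ib$ replaces $y_j$. With (\ref{faithful}) this shows that the $t_b$ are well defined operators on $C$, which commute with $U$ and with each other. It follows that $t_{bb'}=t_{b'b}$. Conjugating by the parity automorphism we get $t_b=0$ for odd $b\in U$. So the algebra $T$ generated by the $t_b$, $b\in U$, consists of even operators. A derivation $\xi$ acts on it by $\xi(t_b)=t_{\xi(b)}$.

For $b\in U$ define a monic polynomial $\chi_b(s)$ of degree $n$ by
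\[
cf(x_1(s-b),\ldots,x_n(s-b))=\chi_b(s)\,cf(x).
\]
Its coefficients are given by Newton's formulas in the $t_{b^j}$, and the Newton expression of order $n+1$ is zero. Also $t_1=n$. By the Razmyslov--Procesi theorem \cite{R,P}, Claim \ref{traces} applies to $T$.

Let $G=T\cdot\ad F\subset\End C$, with the adjoint action of $U$. Then
\begin{equation}\label{CH}
G\chi_b(b)=0,\qquad b\in U.
\end{equation}
Indeed, $(x_0b')f(x)\equiv\sum_i(x_ib')f(x_1,\ldots,x_0,\ldots,x_n)$ modulo $\mathfrak K_{n+1}$. Take $b'=\sum_jb^js^{-j-1}$ and replace $x_i$ by $x_i(s-b)$ for $i\geq1$. The right side becomes a polynomial in $s$. The coefficient of $s^{-1}$ on the left, together with (\ref{faithful}), gives (\ref{CH}). By the Nagata--Higman theorem $U_+$ acts nilpotently on $G/T_+G$. Therefore $G$ is finite over $T$.

\medskip

3. In this step $C$ is any nonzero T-ideal of $L$. Let $\Sigma_m$ be the algebra of symmetric polynomials in $\mu_1,\ldots,\mu_m$. It is spanned by the products $h(\mu_1)\cdots h(\mu_m)$, $h\in K[\mu]$. Given an even $w\in F$, it acts on the homogeneous polynomial maps $u$ of degree $m$ on $\End F=\Hom(V,F)$: the above product sends $u$ to $\varphi\mapsto u(\varphi\cdot h(w))$, where $\varphi\cdot h(w)$ takes $x\in V$ to $\varphi(x)h(w)$.

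A \emph{multiplier algebra} for $C$ is a finitely generated commutative graded algebra $S=K\oplus S_+$ on which the derivations of $F$ act, with the following properties.

(i) It acts on $C$ by even operators commuting with $U$, compatibly with derivations, and $S_+^qC\neq0$ for all $q$.

(ii) It is generated by the values of finitely many homogeneous polynomial maps $s_j:W\to S$. Here $W$ is a space of even elements of $F$ stable under derivations, the $s_j$ are equivariant for derivations, and $s_j(w)$ depends only on the image of $w$ in $L/C$.

(iii) For $w\in W$ and $c\in C$ of degree $m$, the maps $\varphi\mapsto s\varphi(c)$, where $s$ runs over the polynomials in the $s_j(w)$, generate a finite $\Sigma_m$-module.

\begin{claim}\label{multiplier}
No nonzero T-ideal of $L$ has a multiplier algebra.
\end{claim}

\begin{proof}
Suppose that $S$ is one. Replacing $C$ by $S_+C$, we have $C\subset L^2$. For a partition $\pi$ of $\{1,\ldots,k\}$ into $a$ blocks, let $\Delta_\pi$ be the kernel of the map $S^{\otimes k}\to S^{\otimes a}$ which multiplies the factors in each block. We write $\Delta_{ij}$ if the only nontrivial block is $\{i,j\}$. We show by induction on $a$ that
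\[
X=(C^{\otimes k}/\Delta_\pi C^{\otimes k})\otimes M
\]
is noetherian for every $C$-small $M$. For the partitions into singletons this implies that $R$ is good, a contradiction. The case $a=0$ is clear. Let $a\geq1$. We may assume that $M=(L/C)^{\otimes l}$.

Let $B\subset S^{\otimes a}$ be generated by the symmetric tensors
\[
b=\sum_{i=1}^a1\otimes\cdots\otimes s_j(w)^e\otimes\cdots\otimes1,\qquad w\in W,\quad1\leq e\leq a.
\]
The algebra $S^{\otimes a}$ is integral over $B$, so finitely many of these elements generate $B$. The module $X/B_+X$ is $S_+^qC$-small for some $q$. The $B_+$-adic graded module of $X$ is a quotient of $\operatorname{gr}B\otimes X/B_+X$. By Claim \ref{hilbert}, $X$ has the chain condition for $(B,D)$-submodules.

Let $\omega\in X$ have degree $m$ and let $I_\omega$ be the $D$-submodule which it generates. It is spanned by the $\varphi(\omega)$ with $\varphi\in Q=K\cdot\mathrm{id}+\Hom(V,L^2)$. Fix a generator $b$ as above and use its $w$ to define the action of $\Sigma_m$. The algebra $\bigotimes\Sigma_{m_i}$ is finite over $\Sigma_m$ when $\sum m_i=m$. Hence, by (iii), the maps $\varphi\mapsto b^i\varphi(\omega)$, $i\geq0$, generate a finite $\Sigma_m$-module. Since $Q\cdot h(w)\subset Q$, we get $b^rI_\omega\subset\sum_{i<r}b^iI_\omega$ for some $r$. Doing this for the finitely many generators and using (ii), we find a $C$-small submodule $B'\subset B$ such that
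\begin{equation}\label{bounded}
BI_\omega=B'I_\omega.
\end{equation}

Let $D$ act on $Q$ by composition. Then $\varphi^{\otimes m}\mapsto\varphi(\omega)$ defines a symmetric epimorphism $Q^{\otimes m}\to I_\omega$. Put $Q_C=\Hom(V,C)$ and $\Delta=\prod_{i<j}\Delta_{ij}\subset S^{\otimes a}$. Let $I'_\omega$ be the image of $\Delta Q_C^{\otimes a}\otimes Q^{\otimes(m-a)}$, with $I'_\omega=0$ if $m<a$. An element of this image is a sum over the ways of distributing the $a$ arguments from $Q_C$ among the tensor factors of $\omega$. A summand vanishes if one of them falls into a factor $L/C$. Because of $\Delta$, it also vanishes if two of them fall into the same block. In the other summands each block receives exactly one argument, and these summands are linear over the symmetric tensors in $S^{\otimes a}$. Thus $BI'_\omega=I'_\omega$.

The module $I_\omega/I'_\omega$ has a finite filtration by quotients of modules $(C^{\otimes k'}/\mathfrak aC^{\otimes k'})\otimes M'$. Here $M'$ is $C$-small, and $\mathfrak a$ is the sum of the copies of $\Delta$ over all $a$-element subsets of $\{1,\ldots,k'\}$. The zeros of $\mathfrak a$ in $(\Spec S)^{k'}$ have fewer than $a$ distinct coordinates. So $\mathfrak a$ contains a product of ideals $\Delta_{\pi'}$ in which every $\pi'$ has fewer than $a$ blocks. By (ii), each $\Delta_{\pi'}$ is generated by a $C$-small submodule. Filtering by the partial products and using the induction hypothesis, we see that $B'\otimes I_\omega/I'_\omega$ is noetherian. By (\ref{bounded}), so are $BI_\omega/I'_\omega$ and $BI_\omega/I_\omega$.

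Now let $I$ be any submodule of $X$. Then $BI=BI_0$ for a finite sum $I_0\subset I$ of modules $I_\omega$. The module $I/I_0\subset BI_0/I_0$ is noetherian, so $I$ is finitely generated.
\end{proof}

4. Return to $C$ and $T$ of Step 2. The operators $t_{w^j}$ satisfy (iii). Indeed, write $c$ as a sum of elements $c_1f(x)$. For a polynomial $s$ in the $t_{w^j}$, the definition of $t_b$ shows that $s\varphi(c)$ is obtained by the substitution $x\mapsto\varphi(x)$, $y\mapsto w$ from a fixed element of degree $m$ in $V$ of the free Lie superalgebra on $V\oplus Ky$. These elements are spanned by products of $m$ factors $xy^i$, $x\in V$. They form a finite $\Sigma_m$-module, because $K[\mu_1,\ldots,\mu_m]$ does.

Suppose that $C_1$ is abelian. Then $t_{w^j}$ depends only on the image of $w$ in $L/C$. If $\dim T=\infty$, then $T_0$ is a multiplier algebra by Claim \ref{traces}. If $\dim T<\infty$, then $\dim G<\infty$ and some $F^{e+1}$ kills $C$. Replace $C$ by a nonzero T-ideal inside it for which $e$ is minimal. It is not central, so $e\geq1$. The operators from $F^e$ on $C$ supercommute with $U$, and by minimality they generate an algebra which is not nilpotent. Hence the even ones generate a multiplier algebra, with $W$ the even part of $F^e$ and $s_1(w)=\ad w$. Here (iii) holds because $\ad w$ acts as $\mu_1+\cdots+\mu_m$. Both cases contradict Claim \ref{multiplier}. Thus $L$ has no nonzero abelian T-ideals.

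Consequently $\ad$ embeds $C$ in $G$, and $C$ is finite over $T$. In characteristic $0$ derivations preserve associated primes, integral closures of affine domains \cite{S1,S2} and radicals of finite dimensional algebras, and they kill central idempotents. So each of the following replacements gives a nonzero T-ideal. First replace $C$ by the submodule killed by a maximal associated prime $\mathfrak p$. It is torsion free over $T/\mathfrak p$. Extend scalars to the fraction field, take an isotypic component $\fc$ of the socle for the action of $U$, and replace $C$ by $C\cap\fc$. Let $\Omega$ be the centre of the simple algebra which acts on $\fc$. An odd operator $t$ commuting with the right multiplications satisfies $t^2(\fc\fc)=0$, so the field $\Omega$ is even. Finally, let $\widetilde T$ be the integral closure of $T/\mathfrak p$ in $\Omega$, and replace $C$ by the largest $\widetilde T$-submodule contained in it.

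Over $\overline\Omega$ the superalgebra $\fc$ is a direct sum of minimal ideals which are isomorphic simple $U$-modules. If there were more than one, each would annihilate another one, and hence all of $\fc$. Thus $\fc$ is an absolutely simple $U$-module over $\Omega$. We identify it with an ideal of $\fg=\Omega\cdot\ad F\subset\End_\Omega\fc$.

By (\ref{CH}), the eigenvalues of $b\in U$ on $\fg$ are roots of $\chi_b$. So the traces $\tr_{\fg/\fc}(w^j)$, $w$ even, lie in $\widetilde T$ and satisfy (iii). They depend only on the image of $w$ in $L/C$. If $\fg/\fc$ were not nilpotent, some of them would be nonzero, and by Claim \ref{traces} they would generate a multiplier algebra. We conclude that \emph{$\fg/\fc$ is nilpotent}.

Fix $c\geq2$ with $\ad F^c\subset\fc$ and replace $C$ by $CU_+^c\subset L^c$. \emph{From now on $T$ denotes the subalgebra of $\widetilde T$ generated by the $\tr_\fc b$, $b\in U$, and $G=T\cdot\ad F\subset\fg$.} Claim \ref{traces} applies to it, and $G$ and $C$ are finite over $T$ by \cite{P}. Each $t\in\widetilde T$ has the form $\tr(\ad(tz)b)/\tr(\ad(z)b)$ with $z\in C$, $b\in U$. Hence $\Omega$ is the fraction field of $T$.

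\medskip

5. We need two structure theorems over an algebraically closed field of characteristic $0$. A nonabelian minimal ideal of a finite dimensional Lie superalgebra is the tensor product of a simple Lie superalgebra and a Grassmann algebra $\Lambda(n)$, see \cite[\S5.1]{Ka} and \cite{C}. The superalgebra of outer derivations of a finite dimensional simple Lie superalgebra has dimension at most $1$, or is two dimensional and not nilpotent, or is $sl_2$, see \cite[Proposition 5.1.2]{Ka}. Thus its nilpotent subalgebras have dimension at most $1$.

Apply the first theorem to $\overline\Omega\otimes\fc$; this defines a new integer $n$. The radical $\fr$ of $\fc$ is defined over $\Omega$ and is stable under even derivations, including those induced from $F$. Put $\fs=\fc/\fr$ and $d=\dim_\Omega\fs$, and denote the projection by a bar. Let $H\subset\Omega\otimes F$ be the stabilizer of $\fr$, let $\rho$ be its representation on $\fs$, and let $H'=\rho^{-1}(\ad\fs)$. We identify $\ad\fs$ with $\fs$. Then
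\[
F^c\subset H'\subset H,\qquad\dim H/H'\leq1.
\]
The subalgebra $H$ contains all even elements and has codimension at most $n$. Since $\fc$ is a simple module, the map
\begin{equation}\label{coind}
\fc\longrightarrow\Hom_{U(H)}(\Omega\otimes U,\fs),\qquad z\longmapsto(b\mapsto\overline{zb}),
\end{equation}
is injective. By dimension it is bijective, and the codimension of $H$ is $n$.

Consider the flag $H'\subset H\subset H+\Omega F^{c-1}\subset\cdots\subset\Omega\otimes F$. Each term contains the square of the next one, and the factors above $H$ are odd. The flag is an $\Omega$-point of a product of Grassmannians of $F/F^c$. Let $\cB$ be its closure over $K$, and let $\cY$ be the closure of the corresponding point in $\cB\times\Spec T$. Then $\cY\to\Spec T$ is projective and birational. The flag is stable under the derivations of $F$, so they act on $\cB$ and $\cY$. The Pl\"ucker coordinates span a finite dimensional module $\Pi$, which we place in positive degrees. Twists of sheaves refer to this embedding. Over an affine open $\cU\subset\cB$ the variety $\cY$ has coordinate ring $A(\cU)=\cO(\cU)T$. We put $H(\cU)=H\cap(\cO(\cU)\otimes F)$ and define $H'(\cU)$ in the same way.

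In a free Lie superalgebra with an odd generator $g$ and other generators $h$, the kernel of the character $g\mapsto1$, $h\mapsto0$ is freely generated by $gg$, the $h$ and the $hg$. This is a case of the elimination theorem, see \cite{BMPZ}. Apply it repeatedly along the flag. At each factor make a generic linear change of the generators, shrink $\cU$ so that some of them form a basis of the factor, and subtract combinations of these from the others. We obtain an affine open set $\cU$ with two properties.
\begin{itemize}
\item $\cO(\cU)\otimes U$ is free of rank $2^n$ over $U(H(\cU))$.
\item $H(\cU)$ is a free Lie superalgebra over $\cO(\cU)$, and all its free generators, except for at most one generator $g_0$, lie in $H'(\cU)$.
\end{itemize}
Call such a $\cU$ a \emph{chart}. Affine open subsets of charts are charts. Since $K$ is uncountable, the generic choices can be made so that $\cU$ contains any prescribed countable set of scheme points of $\cB$.

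Writing operators as matrices by means of (\ref{coind}), we see that $\tr_\fc b$, $b\in U$, is a sum of traces $\tr\rho(b')$ with $b'\in U(H(\cU))$. Conversely, $\tr_\fc b'=2^n\tr\rho(b')$, because $H$ acts nilpotently on $(\Omega\otimes F)/H$. So the $\tr\rho(b')$ generate $A(\cU)$ over $\cO(\cU)$. Define
\[
\cS(\cU)=A(\cU)\rho(H'(\cU)),\qquad
\cC(\cU)=\{z\in\fc\mid\overline{zb}\in\cS(\cU)\text{ for all }b\in U\}.
\]
By (\ref{coind}), $\cC(\cU)$ is the module coinduced from $\cS(\cU)$. These spaces define coherent sheaves on $\cY$, stable under the derivations of $F$. Each $\cC(\cU)$ is a subalgebra of $\fc$ containing $C$. On $\cB\times\Spec T$ the sheaf $\cS$ is a subquotient of $\cO_\cB\otimes G$.

Let $\cC^j$ consist of the $z$ such that $\overline{zb}=0$ for all products $b$ of fewer than $j$ elements of $F$. For such $z$, the value $\overline{zx_1\cdots x_j}$ vanishes when one of the $x_i$ stabilizes $\fr$, as one sees by moving this factor to the right end. We get a finite filtration and equivariant embeddings
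\begin{equation}\label{layers}
\cC^j/\cC^{j+1}\longrightarrow\Hom_K((F/F^c)^{\otimes j},\cS).
\end{equation}

An element $\eta\in\Hom(V,C)$ defines a derivation of $L$, which acts on $\Omega$, $\fc$ and $\fs$. This action is $T$-linear in $\eta$, so it extends $\Omega$-linearly to all $\eta\in\Hom(V,\fc)$. These operators kill $\cO(\cU)$, since $C\subset L^c$. If $\widehat\eta:F\to\fc$ is the cocycle extending $\eta$, then $\eta(\rho(g))=\overline{\widehat\eta(g)}$ for $g\in H(\cU)$. Moreover,
\begin{equation}\label{leibniz}
\overline{\eta(z)x_1\cdots x_j}=\eta(\overline{zx_1\cdots x_j})-\sum_i\overline{zx_1\cdots\widehat\eta(x_i)\cdots x_j},\qquad x_i\in F.
\end{equation}
Therefore $\fd(\cU)=\Hom(V,\cC(\cU))$ preserves $A(\cU)$, $\cS(\cU)$ and all $\cC^j(\cU)$, and it commutes with (\ref{layers}). It is normalized by $D$, because $[\xi,\eta](x)=\xi(\eta(x))-\widehat\eta(\xi(x))$.

Put $r=2d^2$ and let $F_*$ be the $r$-th derived ideal of $F^c$. Let $Z\subset T$ be the span of the determinants
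\begin{equation}\label{det}
\det\bigl(\tr\rho(y_i)\rho(b_j)\bigr)_{i,j=1}^d,
\end{equation}
where $y_i\in F_*$ and $b_j\in U$ is a product of at most $d^2$ elements of $F_*$. Set $\fz=TZ$. The image of $F_*$ spans $\fs$, and the trace form on the multiplication algebra of $\fs$ is nondegenerate. Hence $\fz\neq0$. The determinant is alternating in the $d$ elements $\rho(y_i)$ of $\fs$. So replacing $y_i$ by $y_iw^j$, for even $w\in F$, and summing over $i$ multiplies it by $\tr\rho(w)^j$. Thus
\begin{equation}\label{absorb}
T_0Z=Z.
\end{equation}

\begin{claim}\label{euler}
For every chart $\cU$ there are $E\in\fd(\cU)$ and an $E$-stable ideal $\fz_\cU\subset A(\cU)$ with the same radical as $\fz A(\cU)$, such that $E$ acts on $\fz_\cU\cC(\cU)$ locally finitely and with positive integer eigenvalues.
\end{claim}

\begin{proof}
Give $g_0$ weight $0$ and the other free generators of $H(\cU)$ weight $1$. The derivation $\partial$ which multiplies by the weight has values in $H'(\cU)$. So $\rho\partial$ is a cocycle $H(\cU)\to\cS(\cU)$. By Shapiro's lemma, and since $\cC(\cU)\to\cS(\cU)$ is onto, there is $E\in\fd(\cU)$ with $E(\rho(g))=\rho(\partial g)$ for $g\in H(\cU)$. Then $E$ acts on $A(\cU)$ and $\cS(\cU)$ by weights. By (\ref{layers}) it is locally finite on $\cC(\cU)$, with nonnegative integer eigenvalues.

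Let $\fz_j\subset A(\cU)$ be generated by the determinants (\ref{det}) with $F_*$ replaced by the derived ideal $H(\cU)^{(j)}$. For $j\geq2$ it is spanned by elements of positive weight, because the subalgebra generated by $g_0$ is metabelian. At a $K$-point of $\Spec A(\cU)$, the quotient of $U(H(\cU))$ by the kernel of the specialized trace form has dimension at most $d^2$. The images in it of the even and odd parts of $H(\cU)^{(j)}$ are therefore constant for $j\geq r$. So all $\fz_j$ with $j\geq r$ have the same zeros. Since
\[
H(\cU)^{(r+c)}\subset\cO(\cU)\otimes F_*\subset H(\cU)^{(r)},
\]
we may take $\fz_\cU=\fz_r$.
\end{proof}

6. Choose a nonzero ideal $\tau\subset\fz$ of $T$, stable under the derivations of $F$, which kills $\cC/AC$ and outside whose zeros $\cY\to\Spec T$ is an isomorphism. One may take the product of $\fz$, the annihilator of $\cC/AC$ and $(T\Pi)(T\Pi)^{-1}$, where $T\Pi$ is the fractional ideal generated by the Pl\"ucker coordinates. From now on \emph{small} means $\tau^qC$-small for some $q$.

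\begin{claim}\label{sections}
There is $e\geq1$ such that, for $\cC'=AC+\fz^e\cC$ and all large $\nu$, the module $C_\nu=H^0(\cY,\cC'(\nu))$ is small modulo the image $C_\nu^\circ$ of $\Sym^\nu\Pi\otimes C$.
\end{claim}

\begin{proof}
By (\ref{absorb}) and Claim \ref{traces}, $\fz G$ is spanned by the products of an element of $Z$, a bounded number of traces of bounded length, and an element of $\ad F$. So it is spanned by the values of finitely many equivariant multilinear maps on $F$. These maps depend $\Omega$-multilinearly on the images of their arguments in $\fg$. Hence their values lie in $\tau^qG$ when an argument represents an element of $\tau^qC$. It follows that $\fz(G/\tau^qG)$ is small for every $q$.

By (\ref{layers}) and the usual Artin--Rees lemma, for large $e$ and $q$ the sheaf $\cC'/AC=\fz^e(\cC/AC)$ has a finite equivariant filtration by subquotients of sheaves $\cO_\cB\otimes N\otimes\fz(G/\tau^qG)$, with $N$ finite dimensional. Now apply Serre's vanishing theorem, which also gives $H^0(AC(\nu))=C_\nu^\circ$ for large $\nu$.
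\end{proof}

We use $\Delta_\pi$ for the ideals of Step 3 formed in $T^{\otimes k}$ or $A(\cU)^{\otimes k}$, and write $Y/\Delta_\pi^p$ for $Y/\Delta_\pi^pY$. We shall prove by induction on the number $a$ of blocks of $\pi$ that
\begin{equation}\label{induction}
X=(C^{\otimes k}/\Delta_\pi^p)\otimes M\quad\text{is noetherian for all $k,p$ and all small $M$.}
\end{equation}
As in Step 3, this contradicts the choice of $R$. Let $a\geq1$, assume (\ref{induction}) for fewer blocks, and fix $\pi$, $p$ and $M$. We may assume that $M$ is a tensor power of some $L/\tau^qC$.

Let $J$ be the set of maps $f:\{1,\ldots,a\}\to\{1,\ldots,k\}$ whose image meets every block. Each $f\in J$ defines an action of $T^{\otimes a}$ on $X$. Put
\[
\fb=\tau^{\otimes a}\prod_{i<j}\Delta_{ij}\subset T^{\otimes a},\qquad X_\nu=(C_\nu^{\otimes k}/\Delta_\pi^p)\otimes M.
\]

\begin{claim}\label{torsion}
For large $\nu$, every $\fb$-torsion $(T^{\otimes a},D)$-subquotient of $X$ or $X_\nu$ is noetherian.
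\end{claim}

\begin{proof}
We treat $X_\nu$; the case of $X$ is the same. By Claim \ref{hilbert} it suffices to consider $X_\nu/\fb^qX_\nu$. By the Artin--Rees lemma this is a subquotient of the direct sum of the quotients of $X_\nu$ by high powers of the separate factors of $\fb$. A power of $\Delta_{ij}$ merges two blocks, at the cost of increasing $p$. A power of $\tau$ replaces all factors in one block by small modules $C_\nu/\tau^{q'}C_\nu$. In both cases only $a-1$ blocks remain. Filter each remaining factor by $C_\nu^\circ\subset C_\nu$. By Claim \ref{sections} the layers are quotients of modules covered by the induction hypothesis.
\end{proof}

Define sheaves on $\cY^k$ by
\[
\cX=(\cC^{\boxtimes k}/\Delta_\pi^p)\otimes M,\qquad\cX'=(\cC'^{\,\boxtimes k}/\Delta_\pi^p)\otimes M,
\]
and let $\cX_q\subset\cX$ be the image of $(\fz^q\cC)^{\boxtimes k}\otimes M$. They are supported on a partial diagonal, and each $f\in J$ makes them quasicoherent sheaves on $\cY^a$. For $q\geq e$ the sheaf $\cX_q$ is a subquotient of $\cX'$.

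\begin{claim}\label{cohomology}
Let $\cG$ be a $D$-stable quasicoherent subquotient of a finite direct sum of copies of $\cX'$, taken with arbitrary $f\in J$. Then $H^i(\cY^a,\cG)$ is noetherian for $i\geq1$, and so is every $\fb$-torsion $(T^{\otimes a},D)$-quotient of $H^0(\cY^a,\cG)$.
\end{claim}

\begin{proof}
Use the Segre embedding and put $B=T^{\otimes a}\otimes\Sym(\Pi^{\otimes a})$. Then $\bigoplus_{\nu\geq0}H^0(\cX'(\nu))=N\otimes M$ with $N$ finite over $B$. The sheaf $\cG$ is associated with a $(B,D)$-subquotient $P=\bigoplus P_\nu$ of a finite sum of such modules. By Claim \ref{hilbert}, the Koszul homology of $P$ with respect to $\Pi^{\otimes a}$ is a finitely generated $(B,D)$-module. It is killed by $\Pi^{\otimes a}$, so it occupies finitely many twists. Thus $P$ has a free resolution of finite length over $\Sym(\Pi^{\otimes a})$ with generators in bounded twists. For large $\nu$ it follows that $H^0(\cG(\nu))=P_\nu$ and that $\cG(\nu)$ has no higher cohomology.

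The dual of the linear resolution of the $\nu$-th power of the irrelevant ideal is an equivariant exact sequence of vector bundles
\[
0\to\cO\to\cO(\nu)\otimes N_0\to\cO(\nu+1)\otimes N_1\to\cdots,
\]
with finite dimensional $N_i$. Tensoring it with $\cG$ shows that $H^i(\cG)$ is a subquotient of $P_{\nu+i}\otimes N_i$. In the same way $H^0(\cX'(\nu+i))$ embeds in the tensor product of a finite dimensional module and the sections of $\cX'$ twisted by $\nu'$ in all $k$ factors. For large $\nu'$ these sections form a quotient of $X_{\nu'}$, by Serre's theorem. Hence Claim \ref{torsion} applies to the $\fb$-torsion subquotients of $H^i(\cG)$. For $i\geq1$ the whole module is $\fb$-torsion, because $\cY^a\to\Spec T^{\otimes a}$ is an isomorphism outside the zeros of $\fb$.
\end{proof}

7. The kernel of $X\to H^0(\cX)$ is $\fb$-torsion, hence noetherian. So it suffices to show that any submodule $I$ of the image of $X$ is finitely generated. We shall do this by resolving $I$ on the charts, up to powers of $\fz$, by sheaves as in Claim \ref{cohomology}.

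For a sheaf on $\cY^a$ we write $\cG(\cU)$ for its sections over the preimage of $\cU^a$. Let $\cX^{J^s}$ be the direct sum of copies of $\cX$ indexed by $(f_1,\ldots,f_s)\in J^s$, each made a sheaf on $\cY^a$ by means of $f_s$. Let
\[
\Phi:\cX^{J^s}(\cU)\to\cX^{J^{s-1}}(\cU)
\]
be the summation over $f_s$. It commutes with $D$ but need not be linear over functions. For $\eta\in\fd(\cU)$, let $\eta^{(j)}$ be its action on the $j$-th factor of $\cC(\cU)^{\otimes k}\otimes M$. Let $\eta^{[i]}$ act on the component $(f_1,\ldots,f_s)$ as the sum of the $\eta^{(j)}$ over the block containing $f_s(i)$. This is well defined, since such a sum preserves $\Delta_\pi^p$. For $\eta=\eta_1\otimes\cdots\otimes\eta_a\in\fd(\cU)^{\otimes a}$ and $\tilde u\in\cC(\cU)^{\otimes k}\otimes M$ put
\[
\delta_\eta\tilde u=\bigl(\eta_1^{(f(1))}\cdots\eta_a^{(f(a))}\tilde u\bigr)_{f\in J}\in\cX^J(\cU).
\]
This expression is $A(\cU)^{\otimes a}$-linear in $\eta$. We apply it componentwise to lifts of elements of $\cX^{J^s}(\cU)$, obtaining elements of $\cX^{J^{s+1}}(\cU)$.

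Let $P\subset H^0(\cX^J)$ be spanned by the $\delta_\eta\tilde u$, where $\eta\in\Hom(V,C)^{\otimes a}$ and $\tilde u\in C^{\otimes k}\otimes M$ lifts some $u\in I$. It is a $(T^{\otimes a},D)$-module, and
\begin{equation}\label{deep}
\Phi(\fb^qP)\subset D_+I\qquad\text{for large }q.
\end{equation}
Indeed, for $t\in\fb^q$ the tensor $t\eta$ lies in $\Hom(V,\tau^qC)^{\otimes a}$. Its factors act as elements of $D_+$, and trivially on $M$ if $q$ is large. Applying them successively to $u$ gives an element of $D_+I$. Expand it as a sum over all maps $f:\{1,\ldots,a\}\to\{1,\ldots,k\}$. The summand indexed by $f$ depends on $t$ as a differential operator of order at most $a$, followed by the map $T^{\otimes a}\to T^{\otimes k}$ defined by $f$. If $f(i)$ and $f(j)$ lie in one block, $i\neq j$, it vanishes in $\cX$ for $q\geq p+a$, because $t\in\Delta_{ij}^q$. The remaining summands add up to $\Phi(t\delta_\eta\tilde u)$.

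Let $\cP^1\subset\cX^J$ be the sheaf of sections which, outside the zeros of $\fb$, belong to the subsheaf generated by $P$. It is quasicoherent and $D$-stable. Since $\tau$ kills $\cC/AC$, the space $\cP^1(\cU)$ contains $\delta_\eta\tilde u$ for all $\eta\in\fd(\cU)^{\otimes a}$ and all $\tilde u$ as above.

We check that $\cP^1(\cU)$ is stable under each $\eta^{[i]}$. It is enough to do this at a closed point outside the zeros of $\fb$. Let $\cO$ be its local ring, let $v$ be a germ of $\cP^1$, and let $\mathfrak a_i$ be the kernel of the map $\cO\otimes T\to\cO$ given by the $i$-th factor. For $\zeta\in\Hom(V,\tau^qC)$, with $q$ large, $D$-stability gives $\sum_i\zeta^{[i]}v\in\cP^1$. The map $h\otimes\zeta\mapsto h\zeta^{[i]}v$ on $\cO\otimes\Hom(V,C)$ kills the multiples of $\mathfrak a_i^p$. The ideals $\mathfrak a_1,\ldots,\mathfrak a_a$ and $\cO\otimes\tau$ are pairwise comaximal. By the Chinese remainder theorem there is an element of $\cO\otimes\Hom(V,\tau^qC)$ which is congruent to $\eta$ modulo $\mathfrak a_i^p$ and to $0$ modulo all other $\mathfrak a_j^p$. Therefore $\eta^{[i]}v\in\cP^1$.

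The modules of sections of $\cX^J$ and $\cX^J/\cP^1$ over affine open sets have countable dimension, so these sheaves have countably many associated points. Choose finitely many charts $\cU_\alpha$ such that the $\cU_\alpha^a$ cover $\cB^a$ and each $\cU_\alpha$ contains all projections of these points. Let $\cU_0$ be their intersection. From now on $\cU$ runs over the intersections of the $\cU_\alpha$. For such $\cU$,
\[
\cX(\cU)\subset\cX(\cU_0),\qquad\cP^1(\cU)=\cP^1(\cU_0)\cap\cX^J(\cU).
\]

We now construct quasicoherent subsheaves $\cP^s\subset\cX^{J^s}$, stable under $D$ and all $\eta^{[i]}$, with $\cP^s(\cU)=\cP^s(\cU_0)\cap\cX^{J^s}(\cU)$. Given $\cP^s$, let $\cK^s(\cU)$ be the kernel of $\Phi$ on $\cP^s(\cU)$. Let $\cP^{s+1}(\cU_0)$ be spanned by the elements
\[
v=\theta_1^{[1]}\cdots\theta_a^{[a]}\,\delta_{\eta_1\otimes\cdots\otimes\eta_a}\tilde u,
\]
where $\tilde u$ lifts some $u\in\cK^s(\cU_0)$, $\eta_i\in\fd(\cU_0)$, and the $\theta_i$ are words, possibly empty, in elements of $\fd(\cU_0)$. By the Leibniz rule this span is stable under $A(\cU_0)^{\otimes a}$ and $D$. Let $\cP^{s+1}$ be its largest extension to a quasicoherent subsheaf of $\cX^{J^{s+1}}$. We have
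\[
\Phi v=\sum_{\sigma\in\mathfrak S_a}(\theta_1\eta_1)^{[\sigma(1)]}\cdots(\theta_a\eta_a)^{[\sigma(a)]}u.
\]
The operator on the right preserves $\cP^s$. Being symmetric in the blocks, it acts in the same way on all components, and so it commutes with $\Phi$. Hence $\Phi\cP^{s+1}(\cU)\subset\cK^s(\cU)$.

A subscript $q$ will denote the intersection with the direct sum of copies of $\cX_q$. Let $\cK^0_q$ be the set of elements of $I$ which have a lift in $(\fz^qC)^{\otimes k}\otimes M$, the same set for all $\cU$. For every $q\geq1$ there is $q'\geq q$ such that
\begin{equation}\label{exact}
\cK^s_{q'}(\cU)\subset\Phi\cP^{s+1}_q(\cU)\qquad\text{for all }s\geq0\text{ and all }\cU.
\end{equation}
Indeed, take $E$ and $\fz_\cU$ from Claim \ref{euler}, and choose $j,q'$ with $\fz^{q'}A(\cU)\subset\fz_\cU^j\subset\fz^qA(\cU)$. An element $u$ on the left has a lift $\tilde u$ with components in $(\fz_\cU^j\cC(\cU))^{\otimes k}\otimes M$. For $s=0$ we use a lift in $(\fz^{q'}C)^{\otimes k}\otimes M$. Then $v=\delta_{E\otimes\cdots\otimes E}\tilde u$ lies in $\cP^{s+1}(\cU)$, and its components lie in the image of $(\fz_\cU^j\cC(\cU))^{\otimes k}\otimes M$. Let $\varepsilon=E^{[1]}\cdots E^{[a]}$ be the product of the actions of $E$ on the $a$ blocks. On that image it is locally finite with positive eigenvalues. So $\varepsilon^{-1}v$ is obtained from $v$ by applying a polynomial in $\varepsilon$, and it belongs to $\cP^{s+1}_q(\cU)$. Finally, $\Phi v=a!\,\varepsilon u$, whence $\Phi(\varepsilon^{-1}v)=a!\,u$.

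Let $H^i$ denote the \v Cech cohomology of the cover by the $\cU_\alpha^a$. We assert that for $i,s\geq1$ and $q\geq e$,
\begin{equation}\label{image}
H^i(\cK^s_{q'})\to H^i(\cK^s_q)\quad\text{has noetherian image for large }q'.
\end{equation}
This is trivial for large $i$, and we use descending induction on $i$, for all $s$ at once. Consider the exact sequence
\[
H^i(\cP^{s+1}_q)\to H^i(\Phi\cP^{s+1}_q)\to H^{i+1}(\cK^{s+1}_q).
\]
Its first term is noetherian by Claim \ref{cohomology}. By the induction hypothesis, $H^i(\Phi\cP^{s+1}_{q_1})\to H^i(\Phi\cP^{s+1}_q)$ therefore has noetherian image for large $q_1$. By (\ref{exact}), the map in (\ref{image}) factors through this map for large $q'$. This proves (\ref{image}).

Choose $q$ such that $H^1(\cK^1_q)\to H^1(\cK^1_e)$ has noetherian image, and take $q'$ as in (\ref{exact}). Put $I_1=\cK^0_{q'}$. Since $\tau\subset\fz$, Claim \ref{torsion} shows that $I/I_1$ is noetherian. Let $I_2$ be the kernel of
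\[
I_1\subset H^0(\Phi\cP^1_q)\to H^1(\cK^1_q)\to H^1(\cK^1_e).
\]
Then $I/I_2$ is noetherian and $I_2\subset\Phi H^0(\cP^1_e)$. By the definition of $\cP^1$, the quotient of $H^0(\cP^1_e)$ by its intersection with $\fb^lP$ is $\fb$-torsion for every $l$. So it is noetherian by Claim \ref{cohomology}. In view of (\ref{deep}), $I/D_+I$ is noetherian. As $D_+$ acts trivially on it, it is finite dimensional, and $I$ is finitely generated. This proves (\ref{induction}), and with it (\ref{goal}).

\medskip

8. Let the cocharacter of $\mathfrak V$ lie in the hook $\lambda_{p+1}\leq q$. Take $V$ of dimension $(p+1|q)$ and consider the relatively free superalgebra
\[
L=F/R=\bigoplus_mP_m(\mathfrak V)\otimes_{\mathfrak S_m}V^{\otimes m},
\]
where $\mathfrak S_m$ acts on $V^{\otimes m}$ with the sign rule. We show that $L$ satisfies Capelli identities. Put $m=(p+1)(q+1)$. By the branching rule, the central idempotent of $K\mathfrak S_m$ for the rectangle with $p+1$ rows and $q+1$ columns annihilates every $P_{m'}(\mathfrak V)$, when it acts on any $m$ of the variables. Its coefficient at the identity is not zero. Hence, given $m$ arguments of the same parity in a value of a multilinear polynomial on $L$, this value is a linear combination of the values obtained by nontrivial permutations of these arguments.

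Let $f$ be multilinear and alternating in $r$ variables of the same parity, and substitute for them left normed monomials $u_i$ in a homogeneous basis of $V$. Call $u_i$ long if its length $|u_i|$ exceeds $2m$. If there are more than $(m-1)(\dim V)^{2m}$ long monomials, then $m$ of them end in the same $2m$ letters. Number these so that $|u_1|\leq\cdots\leq|u_m|$. In their common ending choose suffixes $z_1,\ldots,z_m$ of the same parity and of strictly decreasing lengths, and write $u_i=v_iz_i$. The $v_i$ have the same parity and strictly increasing lengths. A nontrivial permutation of the $v_i$ preserves the parity of each argument and the sum $\sum|u_i|$, and it increases $\sum|u_i|^2$. So our value of $f$ is a combination of values with at most $(m-1)(\dim V)^{2m}$ long arguments. If $r$ is large, the remaining arguments are linearly dependent and these values vanish. The bound on $r$ does not depend on $f$.

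By (\ref{goal}), $R$ is good, and hence finitely generated as a T-ideal. So finitely many multilinear identities of $\mathfrak V$ define a variety $\mathfrak W\supset\mathfrak V$ with the same relatively free superalgebra on $V$. We show by induction on $m$ that $P_m(\mathfrak W)=P_m(\mathfrak V)$, the case $m=1$ being clear. Left normed monomials span $P_m(\mathfrak W)$, so it is a quotient of the module induced from $P_{m-1}(\mathfrak W)=P_{m-1}(\mathfrak V)$. Thus its partitions satisfy $\lambda_{p+2}\leq q$. By the hook theorem of Berele and Regev \cite{BR}, these are exactly the partitions occurring in $V^{\otimes m}$. The kernel of $P_m(\mathfrak W)\to P_m(\mathfrak V)$ vanishes after tensoring with $V^{\otimes m}$ over $\mathfrak S_m$, so it is zero. Hence $\mathfrak W=\mathfrak V$, and Theorem \ref{main} is proved.

\medskip

The statement (\ref{goal}) also applies to $\mathbb Z_2$-graded identities.

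\begin{theorem}\label{super}
Over a field of characteristic $0$, every Lie superalgebra which satisfies Capelli identities has a finite basis of its graded identities. In particular, this holds for every finite dimensional Lie superalgebra and for every superalgebra in the variety which it generates.
\end{theorem}

\begin{proof}
We may extend scalars as before. Let $\mathfrak V$ be the variety defined by the graded identities of the superalgebra, and let the Capelli identities have order $r$. Take $V$ of dimension $(r|r)$. By (\ref{goal}), some finitely based $\mathfrak W\supset\mathfrak V$ has the same free superalgebra on $V$. Let $P_{k,l}$ denote the multilinear component in $k$ even and $l$ odd variables, with $\mathfrak S_k\times\mathfrak S_l$ permuting the variables. The pairs of partitions occurring in $P_{k,l}(\mathfrak V)$ have fewer than $r$ rows each. For $k+l\geq2$, the module $P_{k,l}(\mathfrak W)$ is a quotient of the sum of the modules induced from $P_{k-1,l}(\mathfrak W)$ and $P_{k,l-1}(\mathfrak W)$. By induction on $k+l$ these agree with the components for $\mathfrak V$. So the partitions in $P_{k,l}(\mathfrak W)$ have at most $r$ rows and are detected on $V$. Therefore $P_{k,l}(\mathfrak W)=P_{k,l}(\mathfrak V)$.
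\end{proof}

\begin{corollary}
Over a field of characteristic $0$, the Grassmann envelope of any finite dimensional Lie superalgebra generates a variety all of whose subvarieties are finitely based. So does any Lie subalgebra of an associative PI-algebra.
\end{corollary}

\begin{proof}
For a superalgebra of dimension $(p|q)$ the cocharacter of the envelope lies in the hook $\lambda_{p+1}\leq q$ by \cite{BR}. For a Lie subalgebra of a PI-algebra it lies in a hook by \cite{AR}. The hook condition passes to subvarieties, and Theorem \ref{main} applies.
\end{proof}

\begin{remark}
The classification of simple Lie superalgebras enters only through the inequality $\dim H/H'\leq1$, which gives the positivity of the weights in Claim \ref{euler}. The hook condition is needed to obtain Capelli identities and to pass to finite rank. The argument therefore does not settle the Specht problem for varieties which are not of associative type.
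\end{remark}

\end{document}
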